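\documentclass[12pt,twoside]{article}
\usepackage{amssymb,latexsym,amsthm,amsmath}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\SU}{\mathbf{SU}}
\newcommand{\Aut}{\mathbf{Aut}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cores}{\operatorname{cor}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\begin{document}
\title{\bf Albert algebras and the decomposability problem in degree nine}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
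\begin{abstract}
\noindent
Using Albert algebras and groups of type $E_8$, we show that a division algebra of degree $9$ and exponent $3$, over a field of characteristic not $3$, is a tensor product of two cyclic algebras if and only if the second Chow group of its Severi-Brauer variety is torsion free. Hence such an algebra decomposes as soon as it does so over an extension of degree prime to $3$, and it always decomposes in cohomological dimension $2$.
\end{abstract}

\section{Introduction}
Two classical theorems describe division algebras of small degree. Those of degree $3$ are cyclic, by Wedderburn, and those of degree $4$ and exponent $2$ are products of two quaternion algebras, by Albert (see \cite{A}, Chap.~XI). The next case leads to the following question.
\vskip1mm
\emph{Which division algebras of degree $9$ and exponent $3$ are tensor products of two cyclic algebras of degree $3$?}
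\vskip1mm

Not all of them are (see \cite{Tig}). Karpenko (\cite{Kar}) found a necessary condition: the Chow group $\CH^2$ of the Severi-Brauer variety must be torsion free. This condition descends along extensions of degree prime to $3$. Whether decomposability of algebras of $p$-power degree descends along extensions of degree prime to $p$ is an open problem (see \cite{ABGV}). More is known in exponent $2$. In degree $8$, cohomological invariants detect the decomposability of symplectic involutions (\cite{GPT}) and decompositions adapted to a quadratic subfield (\cite{Ba}), and in cohomological dimension $2$ all algebras of exponent $2$ are products of quaternion algebras (\cite{Kah}). These results depend on quadratic forms. Here we answer the question above by showing that Karpenko's obstruction is the only one.

\begin{theorem*}
Let $k$ be a field of characteristic not $3$, let $A$ be a central division $k$-algebra of degree $9$ and exponent $3$, and let $X$ be its Severi-Brauer variety. The following conditions are equivalent.
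\begin{itemize}
\item[\rm(i)] $A$ is a tensor product of two cyclic algebras of degree $3$.
\item[\rm(ii)] Condition {\rm(i)} holds over some finite extension of $k$ of degree prime to $3$.
\item[\rm(iii)] $\CH^2(X)$ is torsion free.
\item[\rm(iv)] Every element of $H^3(k,\Q_3/\Z_3(2))$ that vanishes over $k(X)$ has the form $[A]\cup(c)$ with $c\in k^\times$.
\end{itemize}
\end{theorem*}

No roots of unity are needed, and $A$ is not assumed to be a crossed product, or even to have a cubic subfield. The new implication is (iv)$\Rightarrow$(i).

Although the statement concerns associative algebras, the proof runs through exceptional structures. The group $\SL_1(A)/\mu_3$ lies in a group $G$ of type $E_8$, and under (iv) we can choose $G$ with trivial Rost invariant. We show in \S4 that $G$ is then split, and in \S5 that root elements of $G$ produce a decomposition of $A$. The splitting of $G$ rests on a comparison, made in \S3, of two Albert division algebras that share a cyclic cubic subfield. Its starting point is the principle used by Thakur (\cite{Th}) for the cyclicity problem: a cubic subfield of one Albert division algebra passes, up to isotopy, to any other with the same invariant mod $3$.

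The closest precedents for \S3 and \S4 are theorems of Rost (\cite{Ro}) on Albert algebras and of Chernousov (\cite{Ch}) on $E_8$. Both allow an extension of degree prime to $3$, which is what we have to avoid. The Rost invariant of $E_8$ was studied on $\SL_9/\mu_3$ by Bermudez and Ruozzi (\cite{BR}). The grading of $E_8$ and the finite subgroup used in \S5 are familiar from the work of Vinberg and Elashvili (\cite{VE}).

Apart from \textbf{2.}(\textbf{a}), the proof of the theorem and its corollaries, \emph{all fields have characteristic $0$}.

\section{Preliminaries}
We collect the known results that will be used. General references are \cite{J}, \cite{KMRT} and \cite{GMS}.
\vskip2mm
\noindent
{\bf (a). Cycles of codimension $2$.} Let $k,A,X$ be as in the theorem. The torsion of $\CH^2(X)$ is killed by $9$.
\begin{itemize}
\item[(i)] This torsion group is isomorphic to the kernel of $H^3(k,\Q_3/\Z_3(2))\to H^3(k(X),\Q_3/\Z_3(2))$ modulo $[A]\cup k^\times$ (\cite{Pe}, Thm.~4.1).
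\item[(ii)] It is zero if $A$ is a tensor product of two algebras of degree $3$ (\cite{Kar}, Prop.~5.3).
\end{itemize}

\noindent
{\bf (b). Albert algebras.} We write $N$, $T$ and $x\mapsto x^\#$ for the norm, the (linear or bilinear) trace and the adjoint of an Albert algebra $J$, and $\times$ for the bilinearized adjoint. Then
\begin{equation}\label{adj}
x^{\#\#}=N(x)x,\qquad x^\#\times(x\times y)=N(x)y+T(x^\#,y)x.
\end{equation}
We use the $3$-fold Pfister form $f_3(J)$ and the class $g_3(J)\in H^3(k,\Z/3)$. For the following facts see (\cite{KMRT}, (19.6), \S39, \S40) and (\cite{J}, Chap.~IX).
\begin{itemize}
\item[(i)] $J$ is a division algebra, that is, $N$ is anisotropic, if and only if $g_3(J)\ne0$. This property is therefore preserved by purely transcendental extensions and by extensions of degree prime to $3$. A first Tits construction has $g_3(J(B,\mu))=[B]\cup(\mu)$, and this class is zero if and only if $\mu$ is a reduced norm of $B$ (\cite{MS}).
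\item[(ii)] A $9$-dimensional subalgebra $H$ of an Albert division algebra $J$ consists of the symmetric elements of an algebra $(B,\sigma)$ of degree $3$ with unitary involution, whose centre $K$ is quadratic \'etale over $k$. The inclusion of $H$ extends to an isomorphism $J(B,\sigma,u,\mu)\cong J$, where $N_B(u)=\mu\bar\mu$, and $J_K\cong J(B,\mu)$. Replacing $(u,\mu)$ by $(bu\sigma(b),N_B(b)\mu)$, $b\in B^\times$, changes this construction by an isomorphism that is the identity on $H$.
\item[(iii)] Put $\sigma_u(x)=u\sigma(x)u^{-1}$. If $J(B,\sigma,u,\mu)$ and $J(B,\sigma,u',\mu')$ have the same $f_3$, then $\sigma_u$ and $\sigma_{u'}$ are conjugate under $B^\times$.
\item[(iv)] If a cubic field extension reduces an Albert division algebra $J$, then it is a subfield of an isotope of $J$ (\cite{PR}, Thm.~2).
\end{itemize}

\noindent
{\bf (c). The Springer decomposition.} Let $L\subset J$ be a cubic subfield and $M$ its orthogonal complement for $T$. The product $\ell\cdot m=-\ell\times m$ makes $M$ an $L$-vector space of dimension $8$. For $m\in M$ write
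\[
m^\#=-Q(m)+\beta(m),\qquad Q(m)\in L,\ \beta(m)\in M.
\]
Then $Q$ is a nondegenerate quadratic form over $L$ and $\beta(\ell\cdot m)=\ell^\#\cdot\beta(m)$ (\cite{KMRT}, \S38.A). If $L/k$ is cyclic, then $Q$ is similar to $f_3(J)_L$. The group $\Aut(J/L)$ of automorphisms fixing $L$ pointwise is simply connected of type $D_4$. The quasi-split group of this type attached to $L$ arises in this way from the split Albert algebra.
\vskip2mm
\noindent
{\bf (d). The Rost invariant.} A torsor $\eta$ under a simple simply connected group has a Rost invariant $r(\eta)\in H^3(k,\Q/\Z(2))$. It is compatible with homomorphisms of Dynkin index $1$, and additive on products. For the split group of type $F_4$, its components are $f_3$ and, up to a universal sign, $g_3$. Let $\bE$ be the split group of type $E_8$. Groups $G$ of type $E_8$ are classified by $H^1(k,\bE)$, so $r(G)$ is defined.
\begin{itemize}
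\item[(i)] The Rost invariant has trivial kernel for quasi-split groups of type $^3D_4$, $E_6$ and $E_7$ (\cite{G1}; \cite{KMRT}, (40.16)), and for split groups of type $D_n$, $n\le7$, by the Arason-Pfister theorem.
\item[(ii)] An isotropic group $G$ of type $E_8$ with $r(G)=0$ is split. Indeed, its class comes from the derived group of a proper Levi subgroup of $\bE$, and (i) applies.
\item[(iii)] A nonsplit group of type $E_8$ has $k$-rank at most $4$. In case of equality, its anisotropic kernel is the spin group of a $3$-fold Pfister form (\cite{Ti}).
\item[(iv)] To groups $G$ of type $E_8$ with $r(G)=0$, Semenov (\cite{Se}) attaches a class $u(G)\in H^5(k,\Z/2)$ that commutes with base change and vanishes if and only if $G$ splits over an extension of odd degree.
\end{itemize}

\noindent
{\bf (e). Subgroups of type $A_2$.} Let $\fg$ be a Lie algebra of type $E_6$ or $E_8$ over an algebraically closed field. A \emph{root element} is a root vector for some Cartan subalgebra.
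\begin{itemize}
\item[(i)] A subalgebra $\fs\cong\mathfrak{sl}_3$ that contains a root element of $\fg$, equivalently, has Dynkin index $1$, belongs to a root subsystem of type $A_2$. Indeed, each root vector of $\fs$ spans the $2$-eigenspace of its coroot in $\fg$, so it is a root vector for any Cartan subalgebra of $\fg$ containing that of $\fs$. The centralizer of $\fs$ is the derived algebra of the centralizer of a Cartan subalgebra of $\fs$. It has type $E_6$ in $E_8$, and type $2A_2$ in $E_6$. In particular, over any field, the centralizer of a split $\fs$ in a split $\fg$ is split.
\item[(ii)] The subalgebra generated by three root elements is spanned by eight fixed Lie monomials in them (\cite{CSUW}, \S5). Thus its dimension is at most $8$, and the triples generating a copy of $\mathfrak{sl}_3$ form an open set. This set is not empty.
\item[(iii)] Under a subsystem subgroup of type $4A_2$, the Lie algebra of type $E_8$ is the sum of the adjoint module and eight irreducible modules of dimension $27$. Each of these is a tensor product of $3$-dimensional modules for three of the four factors. Their central characters are the nonzero vectors of a plane in $\mathbb{F}_3^4$, the tetracode.
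\end{itemize}

\noindent
{\bf (f). The group $\SL_9/\mu_3$.} The subsystem $A_8$ defines a subgroup $\bS=\SL_9/\mu_3$ of $\bE$. The centre of $\bS$ is isomorphic to $\mu_3$, and its centralizer in $\bE$ is $\bS$. The image of $H^1(k,\bS)\to H^1(k,\mathbf{PGL}_9)$ consists of the algebras of degree $9$ and exponent dividing $3$. The fibres are the orbits of the action $\xi\mapsto c\cdot\xi$ of $H^1(k,\mu_3)=k^\times/k^{\times3}$.

If $\xi$ lies over $A$, the twisted group $G_\xi$ of type $E_8$ contains $\SL_1(A)/\mu_3$. If $A$ is split, then $\xi$ lifts to $\SL_9$ and is trivial. Thus every splitting field of $A$ splits $G_\xi$.

\section{Albert algebras with a common cyclic cubic subfield}

\begin{prop}\label{albert}
Let $J,J'$ be Albert division algebras with hyperbolic $f_3$ and with $g_3(J)=g_3(J')$, both containing a cyclic cubic extension $L/k$. Then there is an isomorphism $J\to J'$ that is the identity on $L$.
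\end{prop}

We keep these hypotheses throughout the section. They are preserved by extensions of degree prime to $3$. Write $J=L\oplus M$ and $J'=L\oplus M'$ as in \textbf{2.}(\textbf{c}). A \emph{matching pair} is a nonzero element $(m,m')\in M\oplus M'$ such that
\[
Q(m)=Q'(m'),\qquad N(m)=N'(m').
\]

\begin{lemma}\label{pair}
If there is a matching pair over $k$, then the conclusion of Proposition~\ref{albert} holds.
\end{lemma}
\begin{proof}
As the norms are anisotropic, both $m$ and $m'$ are nonzero. Put $q=Q(m)$, $n=N(m)$ and $w=\beta(m)$. The identities \eqref{adj}, with $x=m$ and $y=c\in L$, give
\begin{equation}\label{table}
\begin{gathered}
Q(w)=q^\#,\qquad \beta(w)=nm-q\cdot w,\\
w\times(c\cdot m)=-nc+(T(qc)-qc)\cdot m.
\end{gathered}
\end{equation}
Suppose $w=\lambda\cdot m$ with $\lambda\in L$. The last formula gives $n=2\lambda q$, so $\lambda\ne0$, and the second then gives $\lambda^\#=q$. Hence $(\lambda+m)^\#=0$, which is impossible. So $H=L\oplus L\cdot m\oplus L\cdot w$ has dimension $9$. By \eqref{table} and the homogeneity of $Q$ and $\beta$, it is closed under the adjoint, and the adjoint is given by formulas that depend only on $q$ and $n$. The adjoint and the trace determine the Jordan product. We may therefore identify $H$, over $L$, with the subalgebra of $J'$ built in the same way from $m'$.

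The rest is the argument of Parimala, Sridharan and Thakur (\cite{PST}), together with the standard computation of reduced norms of unitary elements. Write $J=J(B,\sigma,u,\mu)$ and $J'=J(B,\sigma,u',\mu')$ with initial summand $H$. By \textbf{2.}(\textbf{b})-(iii), $u'=\lambda bu\sigma(b)$ with $\lambda\in k^\times$ and $b\in B^\times$. Taking reduced norms shows that $\lambda^3$, hence $\lambda$, is a norm from $K$. By \textbf{2.}(\textbf{b})-(ii) we may assume $u=u'$. Then $\nu=\mu'/\mu$ satisfies $\nu\bar\nu=1$ and $[B]\cup(\nu)=0$, so $\nu=N_B(b_1)$ for some $b_1\in B^\times$.

Put $\tau=\sigma_u$. Its space of symmetric elements is $uH$, whose nonzero elements are invertible. The subspaces $uHb_1$ and $K+uH$ of $B$ have $k$-dimensions $9$ and $10$, so they contain a common nonzero element $a$. This element is invertible, commutes with $\tau(a)$, and has $N_B(a)\in k^\times\nu$. Thus $z=\nu\,\tau(a)a^{-1}$ satisfies $z\tau(z)=1$ and $N_B(z)=\nu^3\bar\nu/\nu=\nu$. It follows that $(zu\sigma(z),N_B(z)\mu)=(u,\mu')$, and \textbf{2.}(\textbf{b})-(ii) finishes the proof.
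\end{proof}

The next lemma is a form of Rost's theorem (\cite{Ro}). We include a proof.

\begin{lemma}\label{prime}
There is a matching pair over an extension of degree prime to $3$.
\end{lemma}
\begin{proof}
Choose a $5$-dimensional $k$-subspace $V\subset M'$. Let $F=k(\PP(V))$, let $y_0\in V_F$ represent the generic point, and let $F_1$ be the fixed field of a Sylow $3$-subgroup of the absolute Galois group of $F$. Both algebras remain division algebras over $F_1$. The cubic field $F_1(y_0)$ reduces $J'$, hence $J$, so it is a subfield of an isotope of $J_{F_1}$. Every element $w$ of $J_{F_1}$ is a square in the field $F_1(w)$, so all isotopes of $J_{F_1}$ are isomorphic. Thus some $v_0\in J_{F_1}$ has the same minimal polynomial as $y_0$.

Let $Z\subset\PP(V\oplus J)$ be the closure over $k$ of the point $(y_0:v_0)$. It is an integral variety of dimension $4$, and $s=[k(Z):F]$ is prime to $3$. The points $(y:v)$ of $Z$ satisfy
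\begin{equation}\label{charpol}
T(v)=0,\qquad T(v^\#)=T'(y^\#),\qquad N(v)=N'(y).
\end{equation}
In particular $N$ vanishes on $Z\cap\PP(J)$, so all closed points of this set have degree divisible by $3$. The projection $Z\setminus\PP(J)\to\PP(V)$ is finite \'etale of degree $s$ over a dense open set. Take four linear forms on $V$ that define a rational point of this open set. On $Z$ they cut out a reduced fibre of degree $s$, together with $Z\cap\PP(J)$. The intersection class is represented by a zero-cycle supported on this locus (\cite{F}, Chap.~2), whence $\deg Z\equiv s\pmod 3$.

Let $1,\ell_1,\ell_2$ be a basis of $L$, and consider the two linear and two quadratic equations
\[
T(v,\ell_i)=0,\qquad T(v^\#,\ell_i)=T'(y^\#,\ell_i)\qquad(i=1,2).
\]
Their zero set in $Z$ supports a zero-cycle of degree $4\deg Z$, so it has a closed point $(y:v)$ of degree prime to $3$. By these equations and \eqref{charpol}, $v$ is orthogonal to $L$ and $(v,y)$ is a matching pair.
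\end{proof}

\begin{proof}[Proof of Proposition \ref{albert}]
We adapt the descent in Springer's theorem on quadratic forms. Let $d$ be the least degree prime to $3$ of an extension $E=k[t]/(p)$ over which there is a matching pair. By Lemma~\ref{pair} it suffices to show $d=1$. Suppose $d>1$, and let $t_0\in E$ be the class of $t$. Lemma~\ref{pair}, applied over $E$, gives an $L_E$-linear bijection $\varphi:M_E\to M'_E$ with $Q'\circ\varphi=Q$ and $N'\circ\varphi=N$.

Put $e=\lfloor d/2\rfloor$. Let $W$ be the $L$-space of pairs $(m,m')\in M[t]\oplus M'[t]$ of degree at most $e$ with $\varphi(m(t_0))=m'(t_0)$. Then
\[
\dim_LW\ge16(e+1)-8d.
\]
For every element of $W$, the polynomials $Q(m)-Q'(m')\in L[t]$ and $N(m)-N'(m')\in k[t]$ are divisible by $p$.

We claim that the first of these has degree less than $d$, and hence is zero, for some nonzero element of $W$. If $d$ is odd, then $W\ne0$ and $2e<d$, so any nonzero element will do. If $d$ is even, then $\dim_LW\ge16$. Consider the map $W\to M\oplus M'$ that takes the coefficient of $t^e$. If it is not injective, choose a nonzero element of its kernel. Otherwise it is bijective, and we choose the preimage of an isotropic vector of $Q\perp-Q'$, a form that is hyperbolic by \textbf{2.}(\textbf{c}). This proves the claim.

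Take such a pair $(m,m')$. The greatest common divisor of its coordinates in a $k$-basis has degree less than $d$, so it is prime to $p$. After dividing by it, we may assume that the coordinates are coprime. Let $n\le e$ be the degree of the pair. Its leading coefficient $(m_n,m_n')$ satisfies $Q(m_n)=Q'(m_n')$, and it is not a matching pair since $d>1$. So $N(m)-N'(m')$ has degree exactly $3n$. Its quotient by $p$ has degree $3n-d$, which is prime to $3$ and at most $d/2$. This quotient has an irreducible factor $p_1$ of degree prime to $3$. The reduction of $(m,m')$ modulo $p_1$ is a matching pair over $k[t]/(p_1)$, contrary to the choice of $d$.
\end{proof}

\section{Splitting groups of type $E_8$}

\begin{prop}\label{split}
If $\xi\in H^1(k,\bS)$ and $r(G_\xi)=0$, then $G_\xi$ is split.
\end{prop}

We treat quadratic and cubic extensions in turn. The computation of Semenov's invariant in the first lemma follows the method of \cite{GS}. We write $\pf{a}=\langle1,-a\rangle$.

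\begin{lemma}\label{quad}
Let $G$ be of type $E_8$ with $r(G)=0$. If $G$ is split by a quadratic extension and by an extension of odd degree, then $G$ is split.
\end{lemma}
\begin{proof}
Let $\bT\subset\bS$ be the diagonal torus and $\iota\in\bE$ a Chevalley involution, acting by inversion on $\bT$ and by inverse transpose on $\bS$. Twisting $\SL_9$ by $\iota$ and $K=k[\sqrt\alpha]$ gives a special unitary group, whose torsors correspond to hermitian forms $h$ over $K$ of rank $9$ and determinant $1$. Through $\SL_9\rtimes\langle\iota\rangle\to\bE$, such a form defines a group $G(K,h)$ of type $E_8$ that contains a central quotient of $\SU(h)$. It is split if $K$ is split.

Suppose $K$ is a field, and let $h_0$ be the sum of $\langle1\rangle$ and four hyperbolic planes. The roots of $\bE$ are $\epsilon_i-\epsilon_j$ and $\pm(\epsilon_i+\epsilon_j+\epsilon_l)$, with distinct indices. Only eight of them vanish on the split torus of rank $4$ in $\SU(h_0)$. So $G(K,h_0)$ cannot have an anisotropic kernel of type $D_4$, and it is split by \textbf{2.}(\textbf{d})-(iii). Let $q_h$ be the quadratic form $h(x,x)$ over $k$. By (\cite{KMRT}, (31.44)), $r(G(K,h))$ is the Arason invariant of $q_h\perp-\pf{\alpha}$.

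For $\alpha,a_1,a_2,a_3,c\in k^\times$ consider
\begin{equation}\label{herm}
h=\langle1\rangle\perp\langle-c\rangle\otimes\pf{a_1,a_2,a_3}.
\end{equation}
Then $r(G(K,h))=0$, and $q_h$ is a neighbour of the Pfister form $\pi=\pf{\alpha,a_1,a_2,a_3,c}$. If $\pi$ is hyperbolic, then $G(K,h)$ is isotropic, hence split. So $u(G(K,h))$ is an invariant of five square classes, defined over $\Q$, that vanishes when any one of them is trivial. By (\cite{GMS}, Part I, 16.4),
\[
u(G(K,h))=\varepsilon\,(\alpha)\cup(a_1)\cup(a_2)\cup(a_3)\cup(c)
\]
for a constant $\varepsilon\in\Z/2$. Taking all five entries equal to $-1$ over $\mathbb{R}$ gives the compact group, so $\varepsilon=1$.

Now let $G$ be as in the statement, split by $K=k(\sqrt\alpha)$, and suppose that $G$ is not split. By \textbf{2.}(\textbf{d})-(ii) it is anisotropic. A Borel subgroup of $G_K$ then meets its conjugate in a maximal torus defined over $k$, and the Galois group of $K/k$ acts by $-1$ on the characters of this torus. So the class of $G$ comes from $\bT\rtimes\langle\iota\rangle$. The first cohomology of the twist of $\bT$ by $K$ is killed by $2$, while $\SL_9\to\bS$ has degree $3$. Hence the class lifts, and $G\cong G(K,h)$ for some $h$, necessarily anisotropic.

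The form $q_h\perp-\pf{\alpha}$ has dimension $20$ and trivial Arason invariant, so it lies in $I^4k$. Nonzero anisotropic forms in $I^4k$ of dimension less than $24$ have dimension $16$ and are similar to Pfister forms (\cite{H}). Therefore $h=\langle1\rangle\perp h'$, where $q_{h'}$ is similar to a $4$-fold Pfister form divisible by $\pf{\alpha}$. Since $q_{h'}$ determines $h'$, the form $h$ has the shape \eqref{herm}. As $u(G)=0$, the form $\pi$ is hyperbolic (\cite{OVV}). Then $h$ is isotropic, a contradiction.
\end{proof}

\begin{lemma}\label{cubic}
Let $k$ be quadratically closed and $G$ of type $E_8$ with $r(G)=0$. If $G$ is split by a cubic extension $L/k$, then $G$ is split.
\end{lemma}
\begin{proof}
By \textbf{2.}(\textbf{d})-(ii), it is enough to show that $G$ is isotropic. The extension $L/k$ is cyclic; let $\rho$ generate its Galois group.

\emph{A maximal torus split by $L$.} The split group $G_L$ is a rational variety, so its Weil restriction has dense rational points. By \textbf{2.}(\textbf{e})-(ii), there is a root element $x$ over $L$ such that $x,\rho x,\rho^2x$ generate a Lie algebra of type $A_2$. This defines a $k$-subgroup of $G$. It is of inner type because $k$ is quadratically closed, and it is isotropic, hence split, over $L$. Its centralizer has type $E_6$ and is split over $L$. We repeat the construction in this centralizer. The result is a subgroup of $G$ of type $4A_2$, split by $L$. As $k$ is quadratically closed, all four factors are defined over $k$ and are of inner type. Each is the norm one group of an algebra of degree $3$ containing $L$, so each contains the norm one torus of $L$. The product of these tori is a maximal torus of $G$, and $1+\rho+\rho^2=0$ on its characters.

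\emph{Two Albert algebras.} Choose nonorthogonal roots $\gamma,\delta$ of this torus with $\delta$ outside the span of $\gamma,\rho\gamma$. The roots in the span of $\gamma,\rho\gamma,\delta,\rho\delta$ form an irreducible system of rank $4$ on which $\rho$ acts freely. Since $A_4$ has $20$ roots, the type is $D_4$. The orthogonal roots form a second system of type $D_4$. Let $D,D'\subset G$ be the corresponding commuting $k$-subgroups. They are simply connected and split by $L$. Both have type $^3D_4$, because elements of order $3$ in the Weyl group of $D_4$ have nonzero fixed vectors.

The Tits classes of $D$ and $D'$ are killed by $2$ and by $3$, so they vanish. Hence $D$ and $D'$ are twists of the quasi-split group $D_0$ by classes $\eta,\eta'\in H^1(k,D_0)$. By \textbf{2.}(\textbf{c}), these classes define Albert algebras $J,J'\supset L$ with
\[
D=\Aut(J/L),\qquad D'=\Aut(J'/L).
\]
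Both have hyperbolic $f_3$. Undoing the two twists in $G$ gives a group of type $E_8$ with two commuting copies of $D_0$. It has $k$-rank at least $4$, so it is split by \textbf{2.}(\textbf{d})-(iii). Therefore $r(\eta)+r(\eta')=r(G)=0$, which gives $g_3(J)=-g_3(J')$.

If $g_3(J)=0$, then $r(\eta)=0$, so $D$ is quasi-split by \textbf{2.}(\textbf{d})-(i) and we are done. Otherwise $J$ and $J'$ are division algebras. Choose a $9$-dimensional subalgebra of $J'$ containing $L$, as in the proof of Lemma~\ref{pair}. Since $k$ is quadratically closed, it equals $B^+$ for a central division algebra $B$ of degree $3$, and $J'=J(B,\mu)$. By Proposition~\ref{albert}, $J\cong J(B,\mu^{-1})$ by an isomorphism fixing $L$. So $L\subset B^+\subset J$ as well.

\emph{Isotropy.} The automorphisms of $J$, respectively $J'$, that fix $B^+$ pointwise form a subgroup $\SL_1(B)$ of Dynkin index $1$ in $D$, respectively $D'$ (\cite{KMRT}, \S39). By \textbf{2.}(\textbf{e})-(i), these are two factors of a subsystem subgroup of $G$ of type $4A_2$. Again all four factors are defined over $k$ and are of inner type. Let $b_1,\dots,b_4$ be their Brauer classes, with $b_1,b_2\in\{\pm[B]\}$. The eight modules in \textbf{2.}(\textbf{e})-(iii) are pairwise nonisomorphic, so each is defined over $k$. Thus $\sum n_ib_i=0$ for every vector $(n_i)$ of the tetracode.

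A nonzero vector of the tetracode has exactly one zero entry, so $(n_1,n_2)$ can be prescribed. Choose $n_1,n_2\ne0$ with $n_1b_1+n_2b_2=0$. Exactly one of $n_3,n_4$ is nonzero, so $b_3=0$ or $b_4=0$. Hence $G$ contains a split $\SL_3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
Let $\xi$ lie over $A$, and let $F$ be any extension of $k$. By \textbf{2.}(\textbf{f}), $G_\xi$ splits over an extension of $F$ of odd degree. By Lemma~\ref{quad}, if $G_\xi$ splits over a tower of quadratic extensions of $F$, then it splits over $F$. If $G_\xi$ splits over a cubic extension of $F$, then it splits over the quadratic closure of $F$ by Lemma~\ref{cubic}, hence over $F$. By the Merkurjev-Suslin theorem (\cite{MS}), $A$ is split by adjoining finitely many cube roots to $k(\mu_3)$. We descend along this tower.
\end{proof}

It remains to determine how the Rost invariant depends on the choice of $\xi$ over a given algebra.

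\begin{lemma}\label{twist}
There is a sign $\varepsilon$ such that $r(G_{c\cdot\xi})=r(G_\xi)+\varepsilon\,[A]\cup(c)$ for all $\xi\in H^1(k,\bS)$ over $A$ and all $c\in k^\times$.
\end{lemma}
\begin{proof}
For fixed $\xi$, the difference $r(G_{c\cdot\xi})-r(G_\xi)$ is a normalized invariant of $\mu_3$. It therefore equals $b(\xi)\cup(c)$ for a unique $b(\xi)\in H^2(k,\mu_3)$ (\cite{G2}, \S2). Now $b$ is a normalized invariant of $\bS$ with values in the Brauer group. Such invariants form the group $\operatorname{Pic}(\bS)=\Z/3$ (\cite{BM}, Thm.~2.4), generated by $\xi\mapsto[A]$. So $b(\xi)=\varepsilon[A]$ for a constant $\varepsilon\in\Z/3$, and we must exclude $\varepsilon=0$.

Work over $\mathbb{C}$. In a subsystem subgroup of type $4A_2$, with diagonal torus $T$, let $\theta$ be the product of four cyclic permutation matrices. It has order $3$, fixes no nonzero vector of $\operatorname{Lie}(T)$, and permutes the $240$ roots freely. Its centralizer thus has dimension $80$, and we may identify this centralizer with $\bS$. The group $\Gamma=T^\theta$ has character group $\Lambda/(1-\theta)\Lambda\cong(\Z/3)^4$, where $\Lambda$ is the root lattice. No root is trivial on $\Gamma$, because $1-\theta$ multiplies squared lengths by $3$. So the centralizer of $\Gamma'=\langle\theta\rangle\times\Gamma$ is finite.

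Over $F=\mathbb{C}((t_0))\cdots((t_4))$, let $\xi$ be induced from the $\Gamma$-torsor given by the cube roots of $t_1,\dots,t_4$. Since $\Gamma\subset T$, the group $G_\xi$ is split. If $\varepsilon=0$, then $G_{t_0\cdot\xi}$ is split by Proposition~\ref{split}. The flag variety of $\bE$ then has a $\Gamma'$-equivariant point with values in $F(t_0^{1/3},\dots,t_4^{1/3})$. This extension is totally ramified, so specialization gives a complex point fixed by $\Gamma'$. Thus $\Gamma'$ lies in a Borel subgroup, hence in a maximal torus, and its centralizer is not finite. This is a contradiction.
\end{proof}

\section{Proof of the theorem}
We first extract a decomposition of $A$ from a splitting of $G_\xi$.

\begin{prop}\label{decomp}
Let $\xi\in H^1(k,\bS)$ lie over a division algebra $A$. If $G=G_\xi$ is split, then $A$ is a tensor product of two algebras of degree $3$.
\end{prop}
\begin{proof}
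The centre $\mu_3$ of $\SL_1(A)/\mu_3$ defines a $\Z/3$-grading of $\fg=\operatorname{Lie}(G)$, and $\fg_0$ is the space of trace zero elements of $A$. Let $k_2$ be the quadratic closure of $k$, and let $\theta\in G(k_2)$ generate this $\mu_3$. Since $A\otimes k_2$ is a division algebra,
\begin{equation}\label{aniso}
\text{$\theta$ centralizes no nontrivial $k_2$-split torus of $G$.}
\end{equation}

\emph{Step 1. The homogeneous components of a root element $x\in\fg$ generate a Lie algebra $\fs$ of type $A_2$.}

We check this over $k_2$, where $\fs$ is generated by $x,\theta x,\theta^2x$. It is the Lie algebra of a $\theta$-stable group $S$ generated by unipotent subgroups, and $\dim S\le8$. Suppose $S$ has a nontrivial unipotent radical. By Borel-Tits (\cite{BT}), the normalizer of this radical lies in a proper parabolic $k_2$-subgroup. Then $\theta$ lies in a Levi $k_2$-subgroup of this parabolic, contrary to \eqref{aniso}. So $S$ is semisimple, of type $A_1$, $2A_1$ or $A_2$. In the first two cases each factor is defined over $k_2$ and is $\theta$-stable. Then $\theta$ centralizes a one-dimensional $k_2$-torus, and any such torus is split. This again contradicts \eqref{aniso}.

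\emph{Step 2. There are two commuting graded $k$-subalgebras $\fs_1,\fs_2$ of type $A_2$, each containing a root element of $\fg$.}

Since $G$ is split, Step 1 gives $\fs_1$. Its group $S_1$ is isotropic, so it splits over an extension of degree at most $2$. The centralizer $C$ of $S_1$, of type $E_6$, splits over the same extension. Hence the Tits class of $C$ vanishes, and $C$ is the twist of a quasi-split simply connected group $C_0$ by some $\zeta\in H^1(k,C_0)$. Undoing this twist in $G$ gives a group containing $S_1\cdot C_0$. It has $k$-rank at least $5$, so it is split. Thus $r(\zeta)=r(G)=0$, and $C$ is quasi-split by \textbf{2.}(\textbf{d})-(i). Its Lie algebra is graded and contains a root element defined over $k$, namely a highest root vector. Step 1 now gives $\fs_2$.

\emph{Step 3. A basis of $A\otimes k_2$.}

Over $k_2$, the algebras $\fs_1$ and $\fs_2$ are split, and so is their centralizer $\fs_3\oplus\fs_4$, of type $2A_2$. As $\theta$ has order $3$, it preserves each $\fs_i\cong\mathfrak{sl}_3$ and acts there as conjugation by a matrix $y_i$ whose cube is a scalar. By \eqref{aniso} this scalar is not a cube. So in a suitable basis $y_i$ permutes the coordinate axes cyclically. The four diagonal tori generate a split maximal torus $T$ of $G_{k_2}$ that is normalized by $\theta$, with $1+\theta+\theta^2=0$ on its characters.

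As in Lemma~\ref{twist}, $\Gamma=T^\theta\cong(\Z/3)^4$ and no root is trivial on $\Gamma$. Hence $\Gamma$ fixes no nonzero element of $\fg_0\otimes k_2$. Since $\Gamma$ commutes with $\theta$, it lies in $\SL_1(A)/\mu_3$. It therefore acts by automorphisms on $A\otimes k_2$, with fixed algebra $k_2$. Write
\[
A\otimes k_2=\bigoplus_\chi A_\chi,
\]
where $\chi$ runs through the $81$ characters of $\Gamma$. In a division algebra, each $A_\chi$ has dimension at most that of the fixed algebra, so each is a line $k_2z_\chi$. We have $z_\chi^3\in k_2^\times$. The commutators of the $z_\chi$ define an alternating pairing on the characters, which is nondegenerate because $A$ is central.

\emph{Step 4. Descent to $k$.}

For $i=1,2$ let $\ft_i=\fs_i\cap\fg_0$, a $k$-subspace of $A$. In the matrix model of $\fs_i\otimes k_2$, the space $\ft_i\otimes k_2$ is spanned by $y_i$ and $y_i^{-1}$. The group $\Gamma$ acts on this model by diagonal matrices that commute with $y_i$ up to scalars. So there is a character $\chi_i\ne1$ with
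\[
\ft_i\otimes k_2=A_{\chi_i}\oplus A_{\chi_i^{-1}}.
\]
It follows that $L_i=k\oplus\ft_i$ is a subalgebra of $A$, hence a cubic subfield.

The spaces $\ft_1,\ft_2$ commute and meet in $0$. So $\chi_1,\chi_2$ are independent and orthogonal, and they extend to a symplectic basis $\chi_1,\psi_1,\chi_2,\psi_2$. If $D_i$ is the algebra generated by $z_{\chi_i}$ and $z_{\psi_i}$, then $A\otimes k_2=D_1\otimes D_2$, and $D_i$ has degree $3$ and contains $L_i\otimes k_2$.

This decomposition is defined over an extension $k'/k$ of degree $2^n$. Then
\[
[A]=(-1)^n\bigl(\cores_{k'/k}[D_1]+\cores_{k'/k}[D_2]\bigr).
\]
Corestriction commutes with base change, so $L_i$ splits $\cores_{k'/k}[D_i]$. Each of the two summands is therefore represented by an algebra of degree $3$. Comparing degrees, we find that $A$ is their tensor product.
\end{proof}

\begin{proof}[Proof of the theorem]
The implication (i)$\Rightarrow$(ii) is trivial. By \textbf{2.}(\textbf{a})-(ii) and a transfer argument, (ii) implies (iii). By \textbf{2.}(\textbf{a})-(i), (iii) is equivalent to (iv).

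Assume (iv), and suppose first that $k$ has characteristic $0$. Choose $\xi\in H^1(k,\bS)$ over $A$. By \textbf{2.}(\textbf{f}), $r(G_\xi)$ is killed by $9$ and vanishes over $k(X)$, so it lies in $[A]\cup k^\times$. By Lemma~\ref{twist} we may change $\xi$ so that $r(G_\xi)=0$. Propositions~\ref{split} and~\ref{decomp} show that $A$ is a tensor product of two algebras of degree $3$. These are cyclic by Wedderburn's theorem.

Now let $k$ have characteristic $p>0$, $p\ne3$. Choose a complete discretely valued field $F$ of characteristic $0$ with residue field $k$ and uniformizer $\pi$. Let $\tilde A$ be the unramified division $F$-algebra with residue algebra $A$, and $\tilde X$ its Severi-Brauer variety. Every class in $H^3(F,\Q_3/\Z_3(2))$ is uniquely of the form $\alpha+\beta\cup(\pi)$, where $\alpha$ and $\beta$ are lifted from $H^3(k,\Q_3/\Z_3(2))$ and from the $3$-primary Brauer group of $k$.

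The valuation extends to $F(\tilde X)$ with uniformizer $\pi$ and residue field $k(X)$. So if the class vanishes over $F(\tilde X)$, then $\alpha$ and $\beta$ vanish over $k(X)$. In that case $\alpha\in[A]\cup k^\times$ by (iv), and $\beta$ is a multiple of $[A]$ by Amitsur's theorem. Thus $\tilde A$ satisfies (iv), and $\tilde A=\tilde D_1\otimes\tilde D_2$ with factors of degree $3$. These factors have ramification index $1$, and $p\ne3$, so their residue algebras are central of degree $3$ over $k$. They are commuting subalgebras of $A$, which is therefore their tensor product.
\end{proof}

We end with three applications. A central simple algebra of degree $9$ that is not a division algebra has the form $M_3(k)\otimes D$, so it may be included in the first two.

\begin{corollary*}
Suppose $\operatorname{char}(k)\ne3$ and $H^3(k,\Z/3)=0$, as is the case when $k$ has cohomological $3$-dimension at most $2$. Then every central simple $k$-algebra of degree $9$ and exponent $3$ is a tensor product of two cyclic algebras. In particular, it is a $\Z/3\times\Z/3$-crossed product.
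\end{corollary*}
\begin{proof}
Since $\mu_3^{\otimes2}\cong\Z/3$, the group $H^3(k,\Q_3/\Z_3(2))$ has no element of order $3$. So it is zero, and (iv) holds.
\end{proof}

\begin{corollary*}
Let $K/k$ be a separable quadratic extension in characteristic not $3$, and $D$ a central simple $K$-algebra of degree $3$. Then $\cores_{K/k}(D)$ is a tensor product of two cyclic $k$-algebras of degree $3$.
\end{corollary*}
\begin{proof}
This algebra has degree $9$ and exponent dividing $3$. Over $K$ it is the tensor product of $D$ and its conjugate, so (ii) holds.
\end{proof}

The last corollary shows that one cohomology class decides the question.

\begin{corollary*}
Let $A$ be a central division algebra of degree $9$ and exponent $3$ over a field of characteristic $0$, and let $\xi\in H^1(k,\bS)$ lie over $A$. The class
\[
\Delta(A)=r(G_\xi)\ \in\ H^3(k,\Q_3/\Z_3(2))\big/\bigl([A]\cup k^\times\bigr)
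\]
depends only on $A$, and it vanishes if and only if $A$ is a tensor product of two cyclic algebras of degree $3$.
\end{corollary*}
\begin{proof}
Independence of $\xi$ follows from Lemma~\ref{twist}. Condition (iv) implies $\Delta(A)=0$, and this was its only use in the proof of (i).
\end{proof}

\end{document}
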